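\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\dl}{\underline{\dim}_{\rm loc}}
\newcommand{\du}{\overline{\dim}_{\rm loc}}
\newcommand{\El}{\underline E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\br}[1]{\langle #1\rangle}

\title[The mode-locking staircase and its inverse measure]{Multifractal formalism for the mode-locking staircase and its inverse measure}
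\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In a monotone family of critical circle maps, the rotation number is the distribution function of a measure $\mu$ carried by a Cantor set of zero length. The inverse measure $\nu$ gives each rational number the width of its locking interval. For analytic families with negative Schwarzian derivative, we prove that $\mu$ obeys the multifractal formalism at every exponent. We express the $L^q$-spectra and the Hausdorff spectra of $\mu$ and $\nu$ through one function, which depends only on the order of the critical point. The main step is to show that the staircases of any two such families are bi-Lipschitz conjugate, and that the widths of the locking intervals are quasi-multiplicative. The Hausdorff spectra are the same for all smooth families.
\end{abstract}
\maketitle

\section{Introduction}

This paper carries out the multifractal analysis of the mode-locking staircase of critical circle maps, and of the discrete measure obtained by inverting it.

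We first fix the vocabulary. Let $m$ be a finite measure on $\R$ with compact support. Its $L^q$-spectrum is
$$\tau_m(q)=\liminf_{r\to0}\frac{\log\sup\sum_i m(B_i)^q}{\log r}\qquad(q\in\R),$$
where $(B_i)$ runs over the families of disjoint closed balls of radius $r$ centered in the support. For $x$ in the support, $\dl(m,x)$ and $\du(m,x)$ denote the lower and upper limits of $\log m(B(x,r))/\log r$ as $r\to0$. We put
$$\El(m,\alpha)=\{x:\dl(m,x)=\alpha\},\qquad E(m,\alpha)=\{x:\dl(m,x)=\du(m,x)=\alpha\},$$
and $\tau^*(\alpha)=\inf_q(q\alpha-\tau(q))$. A set of negative dimension is understood to be empty. The standard covering bounds (see \cite{Ol}) are
\begin{equation}\label{std}
\begin{aligned}
\dim_H\{x:\dl(m,x)\le\alpha\}&\le q\alpha-\tau_m(q)&&(q\ge0),\\
\dim_H\{x:\du(m,x)\ge\alpha\}&\le q\alpha-\tau_m(q)&&(q\le0).
\end{aligned}
\end{equation}
In particular $\dim_H\El(m,\alpha)\le\tau_m^*(\alpha)$.

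\begin{definition}
The multifractal formalism holds for $m$ at $\alpha$ when $\dim_H\El(m,\alpha)=\tau_m^*(\alpha)$.
\end{definition}

\begin{definition}
If $\mu$ is a continuous probability measure on $[0,1]$ with distribution function $\rho$, its inverse measure $\nu$ is the image under $\rho$ of Lebesgue measure on $[0,1]$.
\end{definition}

Inverse measures were introduced by Mandelbrot and Riedi \cite{MR,RM}. When the support of $\mu$ has zero length, $\nu$ is discrete. Barral and Seuret \cite{BS09} proved the formalism for $\nu$ when $\mu$ is a Gibbs measure on a cookie-cutter set, by means of their theory of heterogeneous ubiquity \cite{BS07}. Yuan \cite{Yu} extended this to random weak Gibbs measures on attractors coded by random subshifts. In these works the contractions which generate the Cantor set, and the potential which generates $\mu$, are part of the data.

One of the examples for which the formalism was invented is not of this kind. Let $\rho(t)$ be the rotation number of
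\begin{equation}\label{arnold}
x\mapsto x+t-\frac1{2\pi}\sin2\pi x .
\end{equation}
The function $\rho$ is a devil's staircase, with one step for each rational number, and the steps fill a set of full measure \cite{Sw}. Jensen, Bak and Bohr \cite{JBB} observed that the remaining set has a dimension near $0.87$, whatever the family with a cubic critical point. Halsey, Jensen, Kadanoff, Procaccia and Shraiman \cite{HJKPS} computed the multifractal spectrum of $\mu=d\rho$ numerically. Artuso, Cvitanovi\'c and Kenny \cite{ACK} predicted a phase transition for it.

On the rigorous side, Graczyk and \'Swi\k{a}tek \cite{GS} estimated the scalings of the steps near a given step. They deduced that $\rho$ is H\"older continuous and that the dimension lies in $[1/3,1)$. Renormalization theory gives universal scaling near parameters whose rotation number has a periodic continued fraction; see \cite{Ya03,GY}. We know of no proof of the multifractal formalism for $\mu$ or for its inverse.

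The obstacle is that the Cantor set lies in parameter space, where no contractions are given. One has to compare infinitely many parameter windows with one another, uniformly over all partial quotients, including those which produce almost parabolic maps. We do this in theorem~\ref{thmA}, and deduce the multifractal structure of $\mu$ and $\nu$ in theorems~\ref{thmB}--\ref{thmD}.

\section{Setting and main results}

We write $A\lesssim B$ for $A\le CB$, and $A\asymp B$ for $A\lesssim B\lesssim A$. Unless we say otherwise, the constants $C,c>0$ and $\theta\in(0,1)$ depend only on the families considered. They may change from line to line.

\subsection{Critical families}
Fix an odd integer $\ell\ge3$. A \emph{critical family of order $\ell$} is a $C^\infty$ map $(t,x)\mapsto f_t(x)$ from $[0,1]\times\R$ to $\R$ such that:
\begin{itemize}
\item $f_t(x+1)=f_t(x)+1$, $\partial_tf_t>0$, $f_0(0)=0$ and $f_1(0)=1$;
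\item $Df_t>0$ outside $\Z$, and $Df_t$ has a zero of order exactly $\ell-1$ at $0$.
\end{itemize}
The family is \emph{regular} if it is real analytic and every $f_t$ has negative Schwarzian derivative outside $\Z$. The family \eqref{arnold} is regular. So is the family $t+c_\ell\int_0^x\sin^{\ell-1}(\pi y)\,dy$, of order $\ell$, where $c_\ell$ normalizes the degree.

The rotation number $\rho(t)$ of $f_t$ is continuous and non-decreasing from $0$ to $1$. It takes each irrational value $x$ at a single parameter $t(x)$. Let $\Lambda$ be the set of these parameters. A rational $r\in[0,1]$ has a \emph{locking interval} $L_r=\rho^{-1}(r)$ of positive length. Since $\Lambda$ is Lebesgue null \cite{Sw}, the measure $\mu=d\rho$ has the inverse measure
$$\nu=\sum_{r\in\Q\cap[0,1]}|L_r|\,\mathrm{Dirac}_r .$$

For a word $w=a_1\cdots a_n$ of positive integers, $[w]$ is the continued fraction $1/(a_1+1/(a_2+\cdots+1/a_n))$, and $[\emptyset]=0$. Let $X_w$ be the open interval with endpoints $[w]$ and $[w1]$. Put
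$$J_w=\rho^{-1}(X_w),\qquad \lambda_w=|J_w|=\nu(X_w),\qquad \delta_w=|X_w|=\mu(J_w).$$
It is classical that $\delta_w\asymp\mathrm{den}([w])^{-2}$, where $\mathrm{den}$ is the denominator, and that $\delta_{vw}\asymp\delta_v\delta_w$. The word formed by the first $n$ partial quotients of an irrational $x$ is denoted by $x|n$.

\subsection{Facts on critical circle maps}
Let $f=f_t$ with $\rho(t)=[a_1a_2\cdots]$ irrational. By \cite{Yo}, $f$ is topologically conjugate to a translation. Let $p_n/q_n$ be the convergents, with $(p_{-1},q_{-1})=(1,0)$ and $(p_0,q_0)=(0,1)$. Put
$$F_n=f^{q_n}-p_n,\qquad c_n=F_n(0),\qquad \eta_n(y)=F_n(c_{n-1}y)/c_{n-1}\quad(0\le y\le1),$$
and let $I_n$ be the interval between $0$ and $c_n$. The $c_n$ alternate in sign, and $F_{n+1}=F_n^{a_{n+1}}\circ F_{n-1}$. For $n\ge1$, the intervals $f^i(I_{n-1})$, $0\le i<q_n$, and $f^i(I_n)$, $0\le i<q_{n-1}$, are the atoms of a partition $\cP_n$ of $\R/\Z$.

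We use five known facts. The first three are the real bounds of Herman and \'Swi\k{a}tek and Yoccoz's lemma on almost parabolic maps; see \cite{Sw} and \cite[sections 3--4 and appendices]{FM1}. They rest on the cross-ratio inequality, whose constant is uniform over a critical family.

\smallskip
\noindent{\bf(F1)} Adjacent atoms of $\cP_n$, and of $f(\cP_n)$, have comparable lengths. An atom of $\cP_{n+k}$ is at most $C\theta^k$ times as long as the atom of $\cP_n$ containing it. Also $|I_0|\asymp1$ and $|I_n|\asymp|I_{n-1}|\asymp|F_n(I_{n-1})|$.

\smallskip
\noindent{\bf(F2)} For $n\ge1$ and $1\le i\le j\le q_n$, the map $f^{j-i}$ has bounded distortion on $f^i(I_{n-1})$. Hence $D\eta_n(y)\asymp y^{\ell-1}$.

\smallskip
\noindent{\bf(F3)} There is $n_0$, equal to $0$ for a regular family, with the following property. Let $n\ge n_0$, $a=a_{n+1}$ and $\Delta_j=F_n^jF_{n-1}(I_n)$. Then
$$|\Delta_j|\asymp|I_{n-1}|\,\br j^{-2}\quad(0\le j\le a),\qquad\text{where }\br j=1+\min(j,a-j).$$
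The intervals $\Delta_0,\dots,\Delta_{a-1},I_{n+1}$ tile $I_{n-1}$ in this order.

\smallskip
\noindent{\bf(F4)} Given two regular families of the same order, there is $n_1\ge1$ such that all their maps $\eta_n$, $n\ge n_1$, lie in a bounded subset of $C^3[0,1]$. If $f$ in the first family and $g$ in the second have irrational rotation numbers $[a_1a_2\cdots]$ and $[a_{k+1}a_{k+2}\cdots]$, where $k\ge0$, then
$$\|\eta_{k+n}(f)-\eta_n(g)\|_{C^0[0,1]}\le C\theta^n\qquad(n\ge n_1).$$

This combines two theorems. By the complex bounds, which are uniform on compact families, all renormalizations of order at least $n_1$ lie in one $C^\omega$-compact set of commuting pairs; see \cite[theorem 3.8 and remark 3.1]{KY}, \cite[theorem 2.25]{GY} and \cite{Ya16}. On such a set, pairs with equal irrational rotation numbers converge exponentially under renormalization, with a uniform constant. This is due to de Faria--de Melo \cite{FM2} and Yampolsky \cite{Ya03}, and is stated in this form in \cite[theorem 2.3]{GM}.

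\smallskip
\noindent{\bf(F5)} Two $C^4$ critical circle maps with the same odd order and the same irrational rotation number are conjugate by a $C^1$ diffeomorphism which matches their critical points \cite{GMM}.

\subsection{Main results}
A superscript indicates the family when two are present.

\begin{theorem}\label{thmA}
Let $\cF$ and $\cG$ be regular families of the same order. Then, for all words $v,w$ and all rationals $r\in[0,1]$,
$$\lambda^\cF_{vw}\asymp\lambda^\cF_v\lambda^\cG_w\qquad\text{and}\qquad|L^\cF_r|\asymp|L^\cG_r|.$$
There is a bi-Lipschitz homeomorphism $H$ of $[0,1]$ such that $\rho^\cG\circ H=\rho^\cF$.
\end{theorem}

It follows that the function
\begin{equation}\label{defT}
T(q)=\sup\Big\{\tau:\ \sum_r\mathrm{den}(r)^{-2q}\,|L_r|^{-\tau}<\infty\Big\},
\end{equation}
computed in any regular family, depends only on $\ell$. We will see that $T$ is a concave increasing $C^1$ bijection of $\R$, and that $\alpha_-=T'(+\infty)$ and $\alpha_+=T'(-\infty)$ satisfy $0<\alpha_-\le2/3\le\alpha_+\le1$. Put $D=-T(0)$. Define $\cT$ by $\cT(-T(q))=-q$, so that $\cT^*(d)=d\,T^*(1/d)$ for $d>0$. If $\alpha_->1/2$, let $q_c$ be the unique solution of $T(q)=q/2$. Otherwise put $q_c=\infty$.

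\begin{theorem}\label{thmB}
For a regular family, the following hold.
\begin{enumerate}
\item $\tau_\mu(q)=\min(T(q),q/2)$ for all $q\in\R$.
\item The multifractal formalism holds for $\mu$ at every $\alpha\in\R$. If $q_c<\infty$, the spectrum has the linear part $q_c(\alpha-1/2)$ on $[1/2,T'(q_c)]$.
\item $\dim_HE(\mu,\alpha)=T^*(\alpha)$ for $\alpha\in[\alpha_-,\alpha_+]$. For other $\alpha$, the set $E(\mu,\alpha)$ is empty, or countable if $\alpha=1/2$.
\item $\rho$ is H\"older continuous with exponent $\min(1/2,\alpha_-)$, and with no larger exponent.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thmC}
For a regular family, the following hold.
\begin{enumerate}
\item $\tau_\nu(s)=\min(\cT(s),2s,0)$ for all $s\in\R$.
\item $\dim_H\El(\nu,d)=Dd$ for $0\le d\le1/T'(0)$, and $\dim_H\El(\nu,d)=\cT^*(d)$ for $1/T'(0)\le d\le1/\alpha_-$. For other $d$ this set is empty.
\item $\dim_HE(\nu,d)=\cT^*(d)$ for $d\in[1/\alpha_+,1/\alpha_-]$, and $E(\nu,0)=\Q\cap[0,1]$. For other $d$ this set is empty.
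\item If $q_c=\infty$, the formalism holds for $\nu$ everywhere. If $q_c<\infty$, it holds for $d\le1/T'(q_c)$ and fails for $1/\alpha_-<d\le2$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thmD}
Let $\cF$ be any critical family and $\cG$ a regular family of the same order. Then $\nu^\cF$ and $\nu^\cG$ have the same lower and upper local dimensions at every point. The map $t^\cF(x)\mapsto t^\cG(x)$ preserves the lower and upper local dimensions of $\mu$, and the Hausdorff dimension of every subset of $\Lambda^\cF$.
\end{theorem}

Thus the formulas for the Hausdorff spectra are valid in all critical families. In the case of $\mu$, one discards the countably many endpoints of the locking intervals.

\begin{remark}
(1) Theorem~\ref{thmC} has the shape of the results of \cite{BS09,Yu}, with $D=\dim_H\Lambda$ as the slope of the linear part. The terms $2s$ and $q/2$ have no counterpart there. They come from the saddle-node bifurcations at the ends of the steps.

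(2) We do not compute $T$, and we do not decide whether $q_c$ is finite. The numerical work \cite{HJKPS,ACK} indicates that it is finite when $\ell=3$. Our theorems cover both alternatives, and show that $\tau_\mu$ is differentiable except at $q_c$.

(3) Several ideas are borrowed. Estimating parameter derivatives by lengths of atoms, and the cubic law in proposition~\ref{geom}, go back to \cite{Sw,GS}. Lemma~\ref{passage} plays the role of the almost parabolic estimates of Khanin and Teplinsky \cite{KT}; we prove it because we need uniform constants. That quasi-multiplicativity yields differentiability was shown by Heurteaux \cite{He} for finite alphabets. Section~\ref{s8} follows the mechanism of \cite{BS07}.
\end{remark}

Section~\ref{s3} expresses the widths of the steps through the dynamical partitions of a single map. Section~\ref{s4} proves theorem~\ref{thmA}, and section~\ref{s5} studies $T$. Section~\ref{s6} estimates the masses of balls. Upper bounds for the Hausdorff spectra are obtained in section~\ref{s7} and lower bounds in section~\ref{s8}. Section~\ref{s9} completes the proofs of theorems~\ref{thmB} and~\ref{thmC}, and section~\ref{s10} proves theorem~\ref{thmD}.

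\section{Estimates for the point masses of $\nu$}\label{s3}

In this section the family is any critical family. For $t\in\Lambda$ and $f=f_t$, put $Z_0=1$, $V_0=1$ and, for $n\ge1$,
$$Z_n=Z_n(t)=\sum_{i=1}^{q_n}\frac1{|f^i(I_{n-1})|},\qquad V_n(y)=\sum_{i=1}^{q_n}Df^{q_n-i}(f^iy).$$
By (F1) and (F2),
\begin{equation}\label{VZ}
V_n(y)\asymp|I_n|\,Z_n\qquad(y\in I_{n-1}).
\end{equation}
Let $n\ge1$, $a=a_{n+1}$, $y\in I_n$ and $y_j=F_n^jF_{n-1}(y)\in\Delta_j$. Splitting the sum which defines $V_{n+1}$ according to $F_{n+1}=F_n^a\circ F_{n-1}$ gives
\begin{equation}\label{rec}
V_{n+1}(y)=DF_n^a(y_0)\,V_{n-1}(y)+\sum_{j=1}^aDF_n^{a-j}(y_j)\,V_n(y_{j-1}).\end{equation}

\begin{lemma}\label{cubic}
For $n\ge n_0$ we have $Z_{n+1}\asymp a_{n+1}^3Z_n$.
\end{lemma}
\begin{proof}
For $n=0$ this is immediate from (F3). For $n\ge1$, (F2) and (F3) give $DF_n^{a-j}(y_j)\asymp|\Delta_a|/|\Delta_j|\asymp\br j^2$. So \eqref{rec} gives $V_{n+1}\asymp V_{n-1}+a^3V_n$. Moreover $V_{n-1}\lesssim V_n$, by the last term of \eqref{rec} at the previous level, or trivially if $n=1$. We conclude by \eqref{VZ} and (F1).
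\end{proof}

The \emph{center} of $L_{p/q}$ is the unique parameter $t_{p/q}$ such that $f_t^q(0)=p$.

\begin{lemma}\label{center}
Let $|w|=n\ge1$ and $t,t'\in J_w\cap\Lambda$. Then
$$|t-t_{[w]}|\asymp1/Z_n(t)\qquad\text{and}\qquad Z_n(t)\asymp Z_n(t').$$
\end{lemma}
\begin{proof}
Write $f=f_t$, $I=I_{n-1}$ and $[w]=p/q$. We treat the case $c_{n-1}>0$; the other is symmetric. Then $c_n<0$, so $t<t_{[w]}$. For $t\le\sigma\le t_{[w]}$ we claim that
\begin{equation}\label{conf}
f_\sigma^i(0)\in f^i(I)\qquad(0\le i\le q).
\end{equation}
Monotonicity gives $f^i_\sigma(0)\ge f^i(0)$. If $f^i_\sigma(0)>f^i(c_{n-1})$ for some $i\le q$, it also gives $f_\sigma^q(0)-p\ge F_n(c_{n-1})>0$. This contradicts $\sigma\le t_{[w]}$.

Take $\sigma=t_{[w]}$ and $z_i=f^i_\sigma(0)$. Then
$$|I_n|=z_q-f^q(0)=\sum_{i=1}^q\big(f^{q-i}(z_i)-f^{q-i}(f(z_{i-1}))\big).$$
By \eqref{conf}, both $z_i$ and $f(z_{i-1})$ lie in $f^i(I)$, and their difference is comparable to $\sigma-t$. So (F1) and (F2) give $|I_n|\asymp(\sigma-t)|I_n|Z_n(t)$. This is the first estimate.

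For the second we may assume $t<t'<t_{[w]}$. The points $f^i(0)$, $1\le i\le q$, cut the circle into arcs. The arc $A_i$ starting at $f^i(0)$ consists of $f^i(I)$ and at most one further atom of $f(\cP_n)$. Hence $|A_i|\asymp|f^i(I)|$, and adjacent arcs are comparable. The same holds for the arcs $A'_i$ defined by $f_{t'}$. By \eqref{conf}, the starting point of $A'_i$ lies in $A_i$. So $A'_i$ is covered by $A_i$ and the next arc, and $A_i$ is covered by $A'_i$ and the previous arc. Thus $|A_i|\asymp|A'_i|$ for all $i$.
\end{proof}

\begin{proposition}\label{geom}
Let $|w|=n\ge n_0$. Then
\begin{enumerate}
\item $\lambda_w\asymp1/Z_n(t)$ for every $t\in J_w\cap\Lambda$;
\item $\lambda_{wa}\asymp a^{-3}\lambda_w$ for $a\ge1$;
\item $|L_{[wa]}|\asymp\lambda_{wa}$ for $a\ge2$.
\end{enumerate}
\end{proposition}
\begin{proof}
For a nonempty word $v$, let $Z_v$ be any value of $Z_{|v|}$ on $J_v\cap\Lambda$. By lemma~\ref{center} the choice only affects constants. Put $Z_\emptyset=1$. The set $J_v\cap\Lambda$ accumulates at both ends of $J_v$. So lemma~\ref{center} shows that $\lambda_v\lesssim1/Z_v$, and that the part of $L_{[v]}$ between its center and $J_v$ has length comparable to $1/Z_v$.

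For $a\ge2$, the rational $[wa]$ is also represented by the word $v=w(a-1)1$, and $J_{wa}$ and $J_v$ lie on opposite sides of $L_{[wa]}$. By lemma~\ref{cubic}, $Z_v\asymp Z_{wa}\asymp a^3Z_w$. Hence $|L_{[wa]}|\asymp1/Z_{wa}$. Since $L_{[w2]}\subset J_w$, we get $\lambda_w\gtrsim1/Z_w$. The three assertions follow.
\end{proof}

We record some consequences. They hold for all words if the family is regular, and for $|w|\ge n_0+2$ in general.

\smallskip
\noindent{\bf(G)} The interval $J_w$ is flanked by the locking intervals $L_{[w]}$ and $L_{[w1]}$, both of length comparable to $\lambda_w$. It is tiled by the intervals $J_{wb}$, $b\ge1$, and the locking intervals between them. These accumulate at the endpoint $e_w$ shared by $J_w$ and $L_{[w]}$. For $b\ge2$, the points of $J_{wb}$ are at distance comparable to $\lambda_wb^{-2}$ from $e_w$. The points of $X_{wb}$ are at distance comparable to $\delta_wb^{-1}$ from $[w]$. Finally $\lambda_{wb}\le\lambda_w-|L_{[w2]}|\le\theta\lambda_w$.

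\section{Quasi-multiplicativity and bi-Lipschitz conjugacy}\label{s4}

Fix two regular families of the same order. The next lemma compares two passages through a narrow channel. Its point is that the bound does not depend on the duration $a$ of the passage.

\begin{lemma}\label{passage}
Let $\eta=\eta_n(f)$ and $\tilde\eta=\eta_{n'}(g)$, where $n,n'\ge n_1$ and $a_{n+1}(f)=a_{n'+1}(g)=a$. Let $y_j=\eta^j(y_0)$ and $\tilde y_j=\tilde\eta^j(\tilde y_0)$, where $y_0\in[\eta(1),1]$ and $\tilde y_0\in[\tilde\eta(1),1]$. Suppose that $\|\eta-\tilde\eta\|_{C^0}$, $|y_0-\tilde y_0|$ and $|y_a-\tilde y_a|$ are at most $\epsilon$. Then
$$|y_j-\tilde y_j|+\Big|\log\frac{D\eta^{a-j}(y_j)}{D\tilde\eta^{a-j}(\tilde y_j)}\Big|\lesssim\epsilon^{1/24}\qquad(0\le j\le a).$$
\end{lemma}
\begin{proof}
We rescale the intervals $\Delta_j$ by $1/c_{n-1}$, so that $y_j\in\Delta_j$. Put $\varphi(y)=y-\eta(y)$. For $j<a$, the interval $\Delta_j$ lies in a fixed interval $[c,1]$, on which $D\eta\asymp1$. So (F2) and (F3) give
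\begin{equation}\label{size}
\varphi\asymp\br j^{-2}\ \text{ on }\Delta_j\quad(j<a),\qquad D\eta^{k-j}(y_j)\asymp\br j^2/\br k^2\quad(j\le k\le a).
\end{equation}
The same holds for $\tilde\eta$. The quantity to be estimated is therefore bounded, and we may assume that $\epsilon$ is small. Let $M=\lfloor\epsilon^{-1/12}\rfloor$. Interpolation with the $C^2$ bound gives $\|\eta-\tilde\eta\|_{C^1}\lesssim\epsilon^{1/2}\le M^{-6}$.

\smallskip
\noindent{\bf Step 1: the two ends.} Put $d_j=y_j-\tilde y_j$. Then $d_{j+1}=D\eta(\xi_j)d_j+O(M^{-6})$, with $\xi_j$ between $y_j$ and $\tilde y_j$. As long as $|d_i|\le1/M$, a product of at most $M$ factors $D\eta(\xi_i)$ is comparable to the product of the corresponding $D\eta(y_i)$. By \eqref{size}, such products over consecutive indices lie between $cM^{-2}$ and $CM^2$ if all the indices satisfy $i\le M$, or all satisfy $i\ge a-M$. An induction forwards from $j=0$ and backwards from $j=a$ therefore gives
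$$|d_j|\lesssim M\cdot M^2\cdot M^{-6}=M^{-3}\qquad\text{if }j\le M\text{ or }j\ge a-M.$$
The sum of $|\log D\eta(y_j)-\log D\tilde\eta(\tilde y_j)|$ over those of these indices which are less than $a$ is $O(M^{-2})$. This proves the lemma when $a\le2M$.

\smallskip
\noindent{\bf Step 2: a model for the middle.} Let $a>2M$. Let $z$ be a point where $\varphi$ attains its minimum $A$ on $\Delta_0\cup\dots\cup\Delta_{a-1}$. By \eqref{size}, $A\asymp a^{-2}$ and $z\in\Delta_i$ with $\br i\asymp a$. Summing lengths gives
\begin{equation}\label{nearz}
|y-z|\lesssim1/\br j\qquad(y\in\Delta_j,\ j<a).
\end{equation}
Hence $\varphi(y)\gtrsim(y-z)^2$. Also $y_0-z\gtrsim1$ and $z-y_{a-1}\gtrsim1$, because $\Delta_1$ and $\Delta_{a-2}$ lie in between. Taylor's formula reads
$$\varphi(y)=Q(y)+O(|y-z|^3),\qquad Q(y)=A+B(y-z)^2 .$$
Evaluating at a small fixed distance from $z$ shows that $B\asymp1$. So $Q\asymp\varphi$, and $\varphi/Q=1+O(1/\br j)$ on $\Delta_j$. Since $|Q'|/Q\lesssim Q^{-1/2}$, the function $Q$ varies by a factor $1+O(1/\br j)$ on $[y_{j+1},y_j]$ for $j\le a-2$.

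Put $\omega=\sqrt{AB}$ and $S(y)=\int_y^\infty Q^{-1}$. Then $0<S<\pi/\omega$ and $Q=A/\sin^2(\omega S)$. By the preceding estimates,
$$S(y_{j+1})-S(y_j)=1+O(1/\br j),\qquad S(y_0)=O(1),\qquad \pi/\omega-S(y_{a-1})=O(1).$$
Thus $\pi/\omega=a+O(\log a)$. For $M\le j\le a/2$ we get $S(y_j)=j+O(\log j)$. For $a/2\le j\le a-M$ we get $\pi/\omega-S(y_j)=a-j+O(\log(a-j))$. In both cases
\begin{equation}\label{sine}
\varphi(y_j)=\frac{A}{\sin^2(\pi j/a)}\big(1+O(M^{-1/2})\big).
\end{equation}

\smallskip
\noindent{\bf Step 3: conclusion.} The ratio $\varphi(y_{i+1})/\varphi(y_i)$ is the mean of $D\eta$ over $[y_{i+1},y_i]$. So it equals $D\eta(y_i)(1+O(\br i^{-2}))$. Multiplying these relations and using \eqref{sine}, we find
$$D\eta^{a-M-j}(y_j)=\frac{\sin^2(\pi j/a)}{\sin^2(\pi M/a)}\big(1+O(M^{-1/2})\big)\qquad(M\le j\le a-M).$$
The main term does not depend on $\eta$. With step 1, this gives the estimate for the derivatives. Finally, for $M\le j\le a-M$, \eqref{nearz} gives $|y_j-y_M|\lesssim1/M$, and likewise for $\tilde y_j$. Hence $|d_j|\lesssim1/M$.
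\end{proof}

\begin{proposition}\label{mult}
If $f$ and $g$ are as in {\rm(F4)}, then $Z_{k+n}(f)\asymp Z_k(f)Z_n(g)$ for all $n\ge0$.
\end{proposition}
\begin{proof}
In this proof, the objects attached to $f$ at level $k+n$ carry the index $n$, and those attached to $g$ carry a tilde. For the two translations to which $f$ and $g$ are conjugate, the sequences $(c_n)$ and $(\tilde c_n)$ are proportional. So there is a homeomorphism $h$ of $\R$ with $h(0)=0$ and $h\circ F_n=\tilde F_n\circ h$ for all $n\ge0$. Let $h_n(\xi)=h(c_{n-1}\xi)/\tilde c_{n-1}$, a homeomorphism of $[0,1]$.

\smallskip
\noindent{\bf Step 1: $h_n$ is exponentially close to the identity.} Let $n>n_1$ and $a=a_{n+1}$. Put $r_n=\eta_n(0)=c_n/c_{n-1}$, so that $|r_n|\asymp1$ and $|r_n-\tilde r_n|\lesssim\theta^n$. For $\xi\in[0,1]$ and $0\le j\le a$, put $Y_{n,j}(\xi)=F_n^jF_{n-1}(c_n\xi)/c_{n-1}$. Then
\begin{equation}\label{ends}
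Y_{n,0}(\xi)=\eta_{n-1}(r_{n-1}r_n\xi)/r_{n-1},\qquad Y_{n,j}=\eta_n^j\circ Y_{n,0},\qquad Y_{n,a}(\xi)=r_n\eta_{n+1}(\xi).
\end{equation}
By \eqref{size}, the maps $Y_{n,j}$ are uniformly Lipschitz. By (F4), \eqref{ends} and lemma~\ref{passage}, $\|Y_{n,j}-\tilde Y_{n,j}\|_{C^0}\lesssim\theta^n$.

Call \emph{branches at level $n$} the maps $Y_{n,j}$, $j<a$, and $Y_{n,*}(\xi)=r_nr_{n+1}\xi$. Their images tile $[0,1]$, and
$$h_n\circ Y_{n,j}=\tilde Y_{n,j}\circ h_{n+1},\qquad h_n\circ Y_{n,*}=\tilde Y_{n,*}\circ h_{n+2}.$$
Given $y\in[0,1]$ and $N\ge1$, we can therefore write
$$y=\Phi_1\circ\dots\circ\Phi_N(\xi),\qquad h_n(y)=\tilde\Phi_1\circ\dots\circ\tilde\Phi_N(\tilde\xi),$$
with $\xi,\tilde\xi\in[0,1]$ and corresponding branches $\Phi_i,\tilde\Phi_i$ at increasing levels. The two compositions differ by at most $C^N\theta^n$. The image of the first is a rescaled atom at least $N$ levels below $I_{n-1}$, so its length is $O(\theta^N)$ by (F1). Take for $N$ a small multiple of $n$. With a new $\theta$, we obtain $\|h_n-\mathrm{id}\|_{C^0}\lesssim\theta^n$.

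\smallskip
\noindent{\bf Step 2: comparison of the recursions.} By step 1 and \eqref{ends}, lemma~\ref{passage} applies to the orbits $Y_{n,j}(\xi)$ and $\tilde Y_{n,j}(h_{n+1}(\xi))$ with an exponentially small $\epsilon$. Hence each coefficient of \eqref{rec} for $f$ at $y$ equals the corresponding coefficient for $g$ at $h(y)$, up to a factor $\exp(O(\theta^n))$. All the coefficients are positive. So the numbers
$$R_n=\sup_{y\in I_{n-1}}\Big|\log\frac{V_n(y)}{V_0(0)\,\tilde V_n(h(y))}\Big|$$
satisfy $R_{n+1}\le\max(R_n,R_{n-1})+C\theta^n$ for $n>n_1$. For $1\le n\le n_1+1$ they are uniformly bounded, by \eqref{VZ} and lemma~\ref{cubic}. So they are uniformly bounded for all $n$. Also
$$|c_n/c_0|=\prod_{i=1}^n|r_i|\asymp\prod_{i=1}^n|\tilde r_i|\asymp|\tilde c_n|.$$
The proposition now follows from \eqref{VZ}.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thmA}]
Apply proposition~\ref{mult} to the maps of $\cF$ and $\cG$ with rotation numbers $[vw111\cdots]$ and $[w111\cdots]$. By proposition~\ref{geom}(1) we get $\lambda_{vw}^\cF\asymp\lambda_v^\cF\lambda_w^\cG$. Every rational in $(0,1)$ is of the form $[wa]$ with $a\ge2$. So the case $v=\emptyset$ and proposition~\ref{geom}(3) give $|L_r^\cF|\asymp|L_r^\cG|$.

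Let $H$ be the increasing homeomorphism which maps each $L_r^\cF$ affinely onto $L_r^\cG$. Both systems of intervals have full measure, so $H$ is bi-Lipschitz.
\end{proof}

\section{The pressure function and Gibbs measures}\label{s5}

In sections~\ref{s5} to~\ref{s9} the family is regular, unless we say otherwise. Constants may now also depend on the exponents, in a locally uniform way. For an irrational $x=[a_1a_2\cdots]$, put
$$u_n=-\log\lambda_{x|n},\qquad g_n=-\log\delta_{x|n},\qquad b_n=\log a_{n+1}.$$
The Cauchy--Schwarz inequality gives $Z_n\ge q_n^2$, and proposition~\ref{geom} gives $u_n\lesssim n+\sum_{i<n}b_i$. Hence
\begin{equation}\label{ug}
n\lesssim u_n\lesssim g_n\le u_n+C\qquad(n\ge1).
\end{equation}

Both $\lambda$ and $\delta$ are quasi-multiplicative, with $\lambda_a\asymp a^{-3}$ and $\delta_a\asymp a^{-2}$. So for $3s+2q>1$ there is a real number $P(s,q)$ such that
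\begin{equation}\label{press}
\sum_{|w|=n}\lambda_w^s\delta_w^q\asymp e^{nP(s,q)},
\end{equation}
and for $3s+2q\le1$ the sums diverge. The function $P$ is convex, and it tends to $+\infty$ at the boundary of its half-plane. Since $\lambda_w,\delta_w\lesssim\theta^{|w|}$, it decreases strictly to $-\infty$ in each variable.

By proposition~\ref{geom}(3), the function \eqref{defT} is characterized by $P(-T(q),q)=0$. Likewise $P(s,-\cT(s))=0$. Hence $T$ and $\cT$ are concave increasing bijections of $\R$, with $T(1)=0$, and
\begin{equation}\label{strict}
T(q)<\frac{2q-1}3,\qquad\cT(s)<\frac{3s-1}2 .
\end{equation}
Moreover, if $P(s,q)=0$ and $\epsilon>0$, then
\begin{equation}\label{summ}
\sum_w\lambda_w^s\delta_w^q\,(\lambda_w^\epsilon+\delta_w^\epsilon)<\infty .
\end{equation}

\begin{proposition}\label{gibbs}
The function $T$ is $C^1$. For each $q$ there are a probability measure $m_q$ on the irrationals and a number $\chi>0$ such that, $m_q$-almost everywhere,
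$$\frac1n\big(u_n,\ g_n,\ -\log m_q(X_{x|n})\big)\longrightarrow\chi\cdot\big(1,\ T'(q),\ T^*(T'(q))\big).$$
\end{proposition}
\begin{proof}
The weights $\psi(w)=\delta_w^q\lambda_w^{-T(q)}$ are quasi-multiplicative, and $\sum_{|w|=n}\psi(w)\asymp1$. So there is a shift-invariant ergodic measure $m_q$ with $m_q(X_w)\asymp\psi(w)$; see \cite{IY}. It is obtained as a limit of Ces\`aro averages of the normalized weights, which are tight because $\sum_a\psi(a)<\infty$. By \eqref{strict}, $\log a_1$ is integrable. Kingman's theorem gives $u_n/n\to\chi$ and $g_n/n\to\chi'$ almost everywhere, with $\chi,\chi'\in(0,\infty)$.

It remains to show that each one-sided derivative $\alpha^\pm$ of $T$ at $q$ equals $\chi'/\chi$. Fix $K>0$. Put $h=\pm K/n$ and $k=T(q+h)-T(q)=\alpha^\pm h+o(h)$. By \eqref{press},
$$\int e^{-hg_n+ku_n}\,dm_q\asymp1$$
for large $n$, with constants independent of $K$. The integral of the square of the integrand is comparable to $\exp(nP(-T(q)-2k,q+2h))$. This is bounded in $n$, because $P$ is locally Lipschitz. So the integrands are uniformly integrable. In the limit we get $\exp(\mp K(\chi'-\alpha^\pm\chi))\asymp1$. Since $K$ is arbitrary, $\alpha^\pm=\chi'/\chi$.
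\end{proof}

By \eqref{ug} and \eqref{strict}, we obtain $0<\alpha_-\le2/3\le\alpha_+\le1$. The function $T^*$ is continuous on $[\alpha_-,\alpha_+]$, where $0\le T^*(\alpha)\le\alpha$, and it equals $-\infty$ elsewhere. In particular $T(q)\le\alpha_-q$ for all $q$. It follows that
\begin{equation}\label{qc}
T(q)\le q/2\iff q\le q_c ,
\end{equation}
and that $q_c>2$.

\section{Pointwise behavior of $\mu$ and $\nu$}\label{s6}

\begin{proposition}\label{balls}
There is $c_0>0$ with the following property. Let $x$ be irrational, $t=t(x)$, $w=x|n$ and $a=a_{n+1}$. If $c_0\lambda_{wa}\le r\le c_0\lambda_w$, then
$$\mu(B(t,r))\asymp\delta_w\min\big((r/\lambda_w)^{1/2},\ ar/\lambda_w\big).$$
If $c_0\delta_{wa}\le r\le c_0\delta_w$, then
$$\nu(B(x,r))\asymp\begin{cases}\lambda_w&\text{if }r\ge|x-[w]|,\\ \lambda_wr/(a\delta_w)&\text{if }r<|x-[w]|.\end{cases}$$
The same holds in any critical family when $n\ge n_0+2$.
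\end{proposition}
\begin{proof}
We first show that
\begin{equation}\label{atscale}
\mu(B(t,c_0\lambda_w))\asymp\delta_w,\qquad\nu(B(x,c_0\delta_w))\asymp\lambda_w .
\end{equation}
For small $c_0$, the first ball lies in the union of $J_w$ and its two flanking locking intervals. The second ball meets only $X_w$, its endpoints, and the intervals $X_{w'}$ given by the other continued fraction expansions of these endpoints. For these, $\delta_{w'}\asymp\delta_w$ and $\lambda_{w'}\asymp\lambda_w$. This gives the upper bounds.

For the lower bounds, fix $k$ and $A$ large in terms of $c_0$. Let $v$ consist of the $k$ partial quotients of $x$ which follow $w$. If one of them exceeds $A$, cut $v$ at the first such place and put $A$ there. By (G), the two balls contain $J_{wv}$ and $X_{wv}$ respectively. Since $v$ ranges over a finite set, \eqref{atscale} follows.

Applied to $w$ and $wa$, \eqref{atscale} settles the case of bounded $a$. Let $a$ be large, so that $|t-e_w|\asymp\lambda_w/a^2$ and $|x-[w]|\asymp\delta_w/a$.

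If $r\le|t-e_w|/2$, the ball $B(t,r)$ meets only intervals $J_{wb}$ with $b\asymp a$. Each of them has mass comparable to $\delta_{wa}$. Its length, and that of the adjacent locking intervals, is comparable to $\lambda_{wa}$. So
$$\mu(B(t,r))\asymp\delta_{wa}r/\lambda_{wa}\asymp\delta_war/\lambda_w ,$$
where \eqref{atscale} supplies the lower bound when $r\asymp\lambda_{wa}$. For larger $r$, we combine this with the following consequence of (G):
\begin{equation}\label{sqrt}
\mu(B(e_w,y))\asymp\delta_w(y/\lambda_w)^{1/2}\qquad(0<y\le c_0\lambda_w).
\end{equation}
This gives the formula for $\mu$.

In the same way, $\nu(B(x,r))\asymp\lambda_{wa}r/\delta_{wa}\asymp\lambda_wr/(a\delta_w)$ if $r\le|x-[w]|/2$. If $|x-[w]|/2<r<|x-[w]|$, the ball meets only intervals $X_{wb}$ with $b\gtrsim a$. With their endpoints, these have total mass $O(\lambda_w/a^2)$. If $r\ge|x-[w]|$, the ball contains the atom at $[w]$, whose mass is comparable to $\lambda_w$.
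\end{proof}

Each endpoint of a locking interval, other than $0$ and $1$, is some $e_w$. By \eqref{sqrt}, $\mu$ has local dimension $1/2$ there. At the rationals, $\nu$ has local dimension $0$. For the remaining points we have the following.

\begin{corollary}\label{loc}
Let $x$ be irrational and $t=t(x)$.
\begin{enumerate}
\item Every limit point of $g_n/u_n$ lies in $[\dl(\mu,t),\du(\mu,t)]$. Every limit point of $u_n/g_n$ lies in $[\dl(\nu,x),\du(\nu,x)]$.
\item If $g_n/u_n\to\alpha$ and $b_n=o(u_n)$, then $t\in E(\mu,\alpha)$ and $x\in E(\nu,1/\alpha)$.
\item $\displaystyle\dl(\mu,t)\le\liminf_n\frac{g_n+b_n}{u_n+2b_n}$ and $\displaystyle\dl(\nu,x)\le\liminf_n\frac{u_n}{g_n+b_n}$.
\end{enumerate}
\end{corollary}
\begin{proof}
The first two assertions follow from \eqref{atscale}. For the third, take radii comparable to $\lambda_w/a^2$ for $\mu$, and the radius $|x-[w]|$ for $\nu$.
\end{proof}

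\section{Lower bounds for the $L^q$-spectra and upper bounds for the Hausdorff spectra}\label{s7}

\begin{proposition}\label{Lq}
We have $\tau_\mu(q)\ge\min(T(q),q/2)$ and $\tau_\nu(s)\ge\min(\cT(s),2s,0)$ for all $q,s\in\R$.
\end{proposition}
\begin{proof}
Consider a packing by balls of a small radius $r$. We may move the centers slightly, and halve or double the radius according to the sign of the exponent. So it suffices to treat $r$-separated centers which lie in $\Lambda$ for $\mu$, and are irrational for $\nu$.

\smallskip
\noindent{\bf The measure $\mu$.} Put $\tau=\min(T(q),q/2)$. Attach to each center the word $w$ and the digit $a$ such that $c_0\lambda_{wa}\le r<c_0\lambda_w$. Fix $w$ and put $N=\lambda_w/r$, so that $a\gtrsim N^{1/3}$. The centers attached to $w$ lie within distance $CN^{1/3}r$ of $e_w$. For each integer $k\ge1$, at most two of them are at a distance in $[(k-1)r,kr)$. By proposition~\ref{balls}, the corresponding balls have mass comparable to $\delta_w(kN)^{-1/2}$. The contribution of $w$ is therefore at most a constant times
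$$\delta_w^qN^{-q/2}\sum_{k\le CN^{1/3}}k^{-q/2}\lesssim\delta_w^q\big(N^{-q/2}+N^{(1-2q)/3}\big)\log(2N)\lesssim\delta_w^qN^{-\tau}\log(1/r).$$
The last step uses \eqref{strict}. Since $\lambda_w>r$, this is at most $r^{\tau-\epsilon}\log(1/r)\,\delta_w^q\lambda_w^{-\tau+\epsilon}$ for any $\epsilon>0$. We sum over $w$ by means of \eqref{summ}, and obtain $\tau_\mu(q)\ge\tau-\epsilon$.

\smallskip
\noindent{\bf The measure $\nu$.} Put $\tau=\min(\cT(s),2s,0)$. Define $w$ by $c_0\delta_{wa}\le r<c_0\delta_w$, and put $N=\delta_w/r$. Boundedly many balls attached to $w$ contain $[w]$, and their mass is comparable to $\lambda_w$. The others are centered at a distance in $[kr,(k+1)r)$ from $[w]$, with $1\le k\le CN^{1/2}$, and have mass comparable to $\lambda_wk/N^2$. By \eqref{strict}, the contribution of $w$ is at most a constant times
$$\lambda_w^s\big(1+N^{-2s}+N^{(1-3s)/2}\big)\log(2N)\lesssim\lambda_w^sN^{-\tau}\log(1/r).$$
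We conclude as before.
\end{proof}

Some level sets are smaller than \eqref{std} predicts. For them we use covers by cylinders.

\begin{proposition}\label{cover}
For all $\alpha\in\R$ and $d\in\R$, we have
$$\dim_H\big(E(\mu,\alpha)\cap\Lambda\big)\le T^*(\alpha),\qquad\dim_H\big(E(\nu,d)\setminus\Q\big)\le\cT^*(d).$$
Moreover $\dim_H\El(\nu,d)\le sd-\cT(s)$ for $d>0$ and $s\le0$.
\end{proposition}
\begin{proof}
Let $P(s,q)=0$ and $\epsilon>0$. If $t(x)\in E(\mu,\alpha)$, then $g_n/u_n\to\alpha$ by corollary~\ref{loc}(1). So all long prefixes $w$ of $x$ satisfy $\lambda_w^{q\alpha+\epsilon}\le\delta_w^q$. By \eqref{summ}, the sum of $\lambda_w^{s+q\alpha+2\epsilon}$ over the words with this property is finite. Hence the dimension is at most $s+q\alpha=q\alpha-T(q)$, and the set is empty if this number is negative.

Similarly, if $u_n/g_n\to d$, then long prefixes satisfy $\delta_w^{sd+\epsilon}\le\lambda_w^s$. The cover by the intervals $X_w$ gives the bound $sd+q=sd-\cT(s)$. For $s\le0$ this argument only needs $\liminf u_n/g_n\ge d$. That holds on $\El(\nu,d)$ by corollary~\ref{loc}(1).
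\end{proof}

\section{Conditioned ubiquity}\label{s8}

We now construct points which are very close to a sparse sequence of rationals, with a prescribed ratio $g_n/u_n$ at the corresponding levels.

\begin{theorem}\label{ubiq}
Let $\alpha\in[\alpha_-,\alpha_+]$ and $\beta\ge0$. There is a probability measure $m$, carried by a set $K$ of irrationals, with the following properties.
\begin{enumerate}
\item For $x\in K$, $g_n/u_n\to\alpha$ and $b_n/u_n\to\beta$ along a subsequence. If $\beta=0$, this holds along the whole sequence.
\item $m$ vanishes on sets of dimension less than $T^*(\alpha)/(\alpha+\beta)$.
\item The image of $m$ under $x\mapsto t(x)$ vanishes on sets of dimension less than $T^*(\alpha)/(1+2\beta)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Write $\gamma=T^*(\alpha)$. Choose exponents $q^{(k)}$ with $T'(q^{(k)})\to\alpha$. Let $m^{(k)}$ be the corresponding measures from proposition~\ref{gibbs}, and $\chi_k(1,\alpha_k,\gamma_k)$ their limit vectors. Then $\alpha_k\to\alpha$ and $\gamma_k\to\gamma$. By Egorov's theorem, there are a set $\Omega_k$ with $m^{(k)}(\Omega_k)>1/2$ and a constant $C_k$ such that, on $\Omega_k$ and for all $n$,
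$$\big\|\big(u_n,g_n,-\log m^{(k)}(X_{x|n})\big)-n\chi_k(1,\alpha_k,\gamma_k)\big\|_\infty\le C_k+n\chi_k/k .$$

\smallskip
\noindent{\bf Step 1: construction.} Choose integers $N_k$ inductively, so large that
$$k+C_k+C_{k+1}+\chi_{k+1}+\sum_{i<k}\chi_iN_i=o(\chi_kN_k).$$
Let $W_k$ be the set of prefixes of length $N_k$ of the points of $\Omega_k$. Put $A_k=\lceil\exp(\beta\chi_kN_k)\rceil$. The set $K$ consists of the numbers $[w_1d_1w_2d_2\cdots]$ with $w_k\in W_k$ and $A_k\le d_k<2A_k$. Under $m$, all these choices are independent, $w_k$ has probability proportional to $m^{(k)}(X_{w_k})$, and $d_k$ is uniform. We call the positions of the digits $d_k$ \emph{special}.

Define $(U_n,G_n,H_n)$ as a sum over the first $n$ positions. A position inside $w_k$ contributes $\chi_k(1,\alpha_k,\gamma_k)$, and the position of $d_k$ contributes $(3,2,1)\log A_k$. By quasi-multiplicativity, uniformly on $K$,
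$$u_n=U_n+o(U_n),\qquad g_n=G_n+o(U_n),\qquad m(X_{x|n})\le e^{-H_n+o(U_n)}.$$
If position $n+1$ is not special, then $U_{n+1}=U_n+o(U_n)$. If it is the position of $d_k$, then
\begin{equation}\label{special}
(G_n,H_n,\log A_k)=U_n\cdot(\alpha,\gamma,\beta)+o(U_n).
\end{equation}
Property (1) follows.

\smallskip
\noindent{\bf Step 2: masses of intervals.} For (2), take $Y_n=G_n$, $\kappa=2$, $\sigma=\gamma/(\alpha+\beta)$, and let the cylinders be the intervals $X_w$. For (3), take $Y_n=U_n$, $\kappa=3$, $\sigma=\gamma/(1+2\beta)$, and let the cylinders be the intervals $J_w$. In both cases $\sigma\le1$, and at a special position \eqref{special} gives
\begin{equation}\label{bal}
H_n=\sigma\big(Y_n+(\kappa-1)\log A_k\big)+o(Y_n).
\end{equation}
So $H\ge\sigma Y-o(Y)$ just after a special position. This inequality persists along the next block, where the ratio of the increments of $H$ and $Y$ is at least $\sigma-o(1)$.

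The cylinders of level $n$ with positive mass are disjoint and have length $e^{-Y_n+o(Y_n)}$. So an interval $B$ of length $r$ meets at most $(2+re^{Y_n})e^{o(Y_n)}$ of them. Let $e^{-Y_{n+1}}\le r<e^{-Y_n}$, and note that $Y_{n+1}\lesssim Y_n$. If position $n+1$ is not special, the mass of $B$ is at most $e^{-H_n+o(Y_n)}\le r^{\sigma-o(1)}$. If it is special, we count at both levels $n$ and $n+1$. The mass of $B$ is then at most
$$e^{-H_n+o(Y_n)}\min\big(1,\ re^{Y_n}A_k^{\kappa-1}\big)\le e^{-H_n+o(Y_n)}\big(re^{Y_n}A_k^{\kappa-1}\big)^\sigma=r^{\sigma-o(1)},$$
by \eqref{bal}. The mass distribution principle gives (2) and (3).
\end{proof}

\section{Conclusion on the spectra of regular families}\label{s9}

\noindent{\bf The sets $E(\mu,\alpha)$ and $E(\nu,d)$.} Let $\alpha\in[\alpha_-,\alpha_+]$. Theorem~\ref{ubiq} with $\beta=0$ and corollary~\ref{loc}(2) give
$$\dim_HE(\mu,\alpha)\ge T^*(\alpha),\qquad\dim_HE(\nu,1/\alpha)\ge T^*(\alpha)/\alpha=\cT^*(1/\alpha).$$
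With proposition~\ref{cover}, this proves theorems~\ref{thmB}(3) and~\ref{thmC}(3).

\smallskip
\noindent{\bf The $L^q$-spectra.} For $\alpha=T'(q)$, \eqref{std} now gives $q\alpha-T(q)=T^*(\alpha)\le q\alpha-\tau_\mu(q)$. So $\tau_\mu\le T$, and in the same way $\tau_\nu\le\cT$. A single ball centered at some $e_w$ gives $\tau_\mu(q)\le q/2$, by \eqref{sqrt}. A ball centered at an atom gives $\tau_\nu\le0$. Since $\nu(B(2r,r))\asymp r^2$, we also have $\tau_\nu(s)\le2s$. With proposition~\ref{Lq}, this proves theorems~\ref{thmB}(1) and~\ref{thmC}(1).

\smallskip
\noindent{\bf The sets $\El(\mu,\alpha)$.} By \eqref{std}, only the lower bound is needed. If $q_c=\infty$, then $\tau_\mu=T$ by \eqref{qc}, and the result follows from theorem~\ref{thmB}(3).

Let $q_c<\infty$ and $\alpha_c=T'(q_c)$. Then $\tau_\mu^*$ equals $T^*$ on $[\alpha_c,\alpha_+]$, equals $q_c(\alpha-1/2)$ on $[1/2,\alpha_c]$, and is $-\infty$ elsewhere. The first interval is covered by theorem~\ref{thmB}(3), and the value $1/2$ by the points $e_w$.

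For $1/2<\alpha<\alpha_c$, choose $\beta>0$ such that $\alpha=(\alpha_c+\beta)/(1+2\beta)$. Apply theorem~\ref{ubiq} to $(\alpha_c,\beta)$. By corollary~\ref{loc}(3), the resulting measure on parameters is carried by $\{\dl(\mu,\cdot)\le\alpha\}$. It vanishes on sets of dimension less than
$$\frac{T^*(\alpha_c)}{1+2\beta}=\frac{q_c(\alpha_c-1/2)}{1+2\beta}=q_c(\alpha-1/2).$$
By \eqref{std} with $q=q_c$, it therefore vanishes on $\{\dl(\mu,\cdot)\le\alpha'\}$ for every $\alpha'<\alpha$. So it is carried by $\El(\mu,\alpha)$. This proves theorem~\ref{thmB}(2).

\smallskip
\noindent{\bf The sets $\El(\nu,d)$.} On $[0,D]$ we have $\tau_\nu=\cT$, and $\cT(D)=0$. So \eqref{std} and proposition~\ref{cover} give, for $d>0$,
$$\dim_H\El(\nu,d)\le\inf_{s\le D}\big(sd-\cT(s)\big).$$
This is the value announced in theorem~\ref{thmC}(2). For $d\in[1/T'(0),1/\alpha_-]$ it is attained, by theorem~\ref{thmC}(3). The set $\El(\nu,0)$ contains the rationals, and has dimension $0$ by \eqref{std}.

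For $0<d<1/T'(0)$, apply theorem~\ref{ubiq} with $\alpha=T'(0)$ and $\beta=1/d-T'(0)$. The measure $m$ is carried by $\{\dl(\nu,\cdot)\le d\}$. Since $T^*(T'(0))=D$, it vanishes on sets of dimension less than $Dd$. By \eqref{std} with the exponent $D$, it is carried by $\El(\nu,d)$. This proves theorem~\ref{thmC}(2).

By \eqref{qc}, the inequality $\cT(s)\le2s$ holds exactly when $s\ge-q_c/2$. So $\tau_\nu^*$ agrees with the lower spectrum just found for all $d$ if $q_c=\infty$, and for $d\le1/T'(q_c)$ otherwise. In the second case $1/\alpha_-<2$. On $(1/\alpha_-,2]$ we then have $\tau_\nu^*\ge0$, while the level sets are empty. This proves theorem~\ref{thmC}(4).

\smallskip
\noindent{\bf The H\"older exponent.} For $q>0$, \eqref{press} gives $\delta_w\le C_q\lambda_w^{T(q)/q}$. Apply this to the $k$-fold repetition of $w$, take $k$-th roots, and let $k$ and then $q$ tend to infinity. By quasi-multiplicativity we get $\delta_w\lesssim\lambda_w^{\alpha_-}$. Proposition~\ref{balls} then gives
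$$\mu(B(t,r))\lesssim\delta_w(r/\lambda_w)^{1/2}\lesssim r^{\min(1/2,\alpha_-)}\qquad(t\in\Lambda).$$
Every open interval of positive mass meets $\Lambda$, so $\rho$ is H\"older continuous with this exponent. The exponent is optimal because $E(\mu,1/2)$ and $E(\mu,\alpha_-)$ are nonempty. This proves theorem~\ref{thmB}(4). \qed

\section{Hausdorff spectra of smooth families}\label{s10}

We prove theorem~\ref{thmD}. Let $x$ be irrational. The $C^1$ conjugacy of (F5), between the maps of $\cF$ and $\cG$ with rotation number $x$, sends atoms to atoms. So their sums $Z_n$ are comparable, with a constant depending on $x$. By proposition~\ref{geom}(1), there is $N(x)<\infty$ such that
$$N(x)^{-1}\le\lambda^\cF_{x|n}/\lambda^\cG_{x|n}\le N(x)\qquad\text{for all }n .$$
Proposition~\ref{balls} gives $\nu^\cF(B(x,r))\asymp\nu^\cG(B(x,r))$ for small $r$, with constants depending on $x$. Both measures have atoms at all rationals, so the first assertion follows.

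By the same proposition, the graph of $R\mapsto-\log\mu(B(t(x),e^{-R}))$ stays at a bounded distance from the polygonal line with vertices $(u_n,g_n)$ and $(u_n+2b_n,g_n+b_n)$. Passing from $\cF$ to $\cG$ moves these vertices by a bounded amount. So the local dimensions of $\mu$ are preserved.

Finally, let $x\ne x'$ be irrationals whose longest common prefix $w$ has length at least $n_0$. Let $a\ne a'$ be their next partial quotients. By proposition~\ref{geom}, in each of the two families,
$$|t(x)-t(x')|\asymp\lambda_w\,|a^{-2}-a'^{-2}|.$$
So for each $N\in\N$ and each word $v$ of length $n_0$, the map $t^\cF(x)\mapsto t^\cG(x)$ is bi-Lipschitz on $\{t^\cF(x):x\in X_v\setminus\Q,\ N(x)\le N\}$. These countably many sets cover $\Lambda^\cF$. Hence Hausdorff dimension is preserved. \qed

\end{document}
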